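\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\newtheorem*{Theorem}{Theorem}
\newtheorem*{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\begin{document}

\title{Analytically integrable potentials on flat tori are separable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all real-analytic potentials on a flat torus of any dimension
whose natural Hamiltonian system has a complete set of real-analytic
integrals. They are the sums of functions of mutually orthogonal linear
coordinates. The integrals are not assumed to be polynomial in the momenta,
and the potential is not assumed to be small or to be a trigonometric
polynomial.
\end{abstract}

MSC2020: 37J30, 37J35, 70H06, 70H07

\section{Introduction}

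Let $T^d=\R^d/\Gamma$ be a flat torus, $d\ge 2$, and let $V$ be a
real-analytic function on it. We ask for which $V$ the natural Hamiltonian
system
\[
  H=\tfrac12|p|^2+V(x)
\]
is integrable. There are several reasons to ask this without restricting the
form of the integrals:

\begin{enumerate}
\item It is a basic case of Poincar\'e's problem on the existence of
single-valued analytic integrals \cite{Poincare}.

\item Work on natural systems on closed surfaces concentrates on integrals
polynomial in the momenta. The usual justification, given for example by
Dullin and Matveev \cite{DM}, is that an analytic integral produces a
polynomial one. The classical argument takes homogeneous components. It works
if $V=0$, or if $\frac12|p|^2+\eps V$ has an integral that is analytic in
$\eps$ as well. For one fixed nonconstant potential it does not apply, since
the components of different degrees are coupled by an infinite recursion.

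\item The sphere carries integrable natural systems without linear or
quadratic integrals, such as the Goryachev--Chaplygin system and the system
of \cite{DM}. For nonconstant potentials the torus is conjectured to carry
none. This is listed as open in \cite[\S 3.1.1]{BMMT} even for a flat metric
and polynomial integrals.
\end{enumerate}

\subsection{The result}

Write $V=\sum_{\gamma\in\Gamma^*}V_\gamma e^{i\gamma\cdot x}$, where
$\Gamma^*=\{\gamma:\gamma\cdot\Gamma\subset2\pi\mathbb Z\}$. The vectors
$\gamma\ne0$ with $V_\gamma\neq0$ are the \emph{wave vectors} of $V$. We call
$V$ \emph{separable} if any two of them are parallel or orthogonal.
Equivalently, $V=\sum_jV_j(x_j)$ in suitable orthonormal coordinates. In this
case the functions $\frac12p_j^2+V_j(x_j)$ are $d$ independent commuting
integrals.

Consider $H_\eps=\frac12|p|^2+\eps V$ and look for formal invariant tori
\begin{equation}\label{tori}
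 p=k+\nabla S(x,k),\qquad S=\sum_{l\ge1}\eps^lS_l(x,k),\qquad
 \langle S_l\rangle=0 .
\end{equation}
Here $\nabla$ is the gradient in $x$, and $\langle\cdot\rangle$ is the mean
over $T^d$. The function $H_\eps$ is constant on (\ref{tori}) if
\begin{equation}\label{rec}
 k\cdot\nabla S_l=\langle R_l\rangle-R_l,\qquad
 R_1=V,\qquad R_l=\frac12\sum_{i=1}^{l-1}\nabla S_i\cdot\nabla S_{l-i}.
\end{equation}
Solving (\ref{rec}) requires division by the small denominators
$\gamma\cdot k$. We say that $V$ \emph{has finitely many resonances} if there
are pairwise non-parallel unit vectors $n_1,\dots,n_M$, each parallel to a
vector of $\Gamma^*$, such that (\ref{rec}) has a solution of the following
form: every $S_l$ is a polynomial in $k$ with real-analytic coefficients on
$T^d$, divided by a power of
\[
 \Delta(k)=\prod_j n_j\cdot k .
\]
The hyperplanes $n_j\cdot k=0$ are called \emph{walls}. The solution is then
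unique and real, and $S_l$ is homogeneous of degree $1-2l$ in $k$.

\begin{Proposition}
A real-analytic potential with finitely many resonances is separable.
\end{Proposition}

\begin{Theorem}
Let $V$ be a real-analytic function on a flat torus $T^d$, $d\ge2$. The
following statements hold:
\begin{enumerate}
\item Suppose that for some $h_1$ there are real-analytic integrals
$F_1=H,F_2,\dots,F_d$ on $\{H>h_1\}$ with
$dF_1\wedge\dots\wedge dF_d\not\equiv0$. Then $V$ is separable.

\item Let $d=2$. Suppose that uncountably many levels $\{H=h\}$ with
$h>\max V$ carry a nonconstant real-analytic integral. Then $V$ is separable.
\end{enumerate}
\end{Theorem}

Thus, on flat tori, analytic integrability, polynomial integrability and
separability are the same property. In dimension two, a potential that is not
separable has no nontrivial analytic integral on any band of energies above
its maximum.

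\subsection{Why the result is new}

The closest earlier result is the theorem of Kozlov and Treshchev \cite{KT}.
They obtained the same conclusion when $V$ is a trigonometric polynomial and
$H_\eps$ has a complete set of integrals that are power series in $\eps$.
Their proof works at the vertices of the convex hull of the wave vectors, and
a general analytic potential has no such vertices. Combot \cite{Combot}
studied rational integrals for trigonometric polynomials, and Henheik
\cite{Henheik} proved deformational rigidity results on the two-torus. For
general potentials the published results known to us concern $d=2$ and
polynomial integrals of degree at most five
\cite{Bialy,DK,Mironov,DKT,AA}.

The Theorem removes the restrictions on the potential and on the integrals
together. The proof has two new steps. The first shows that analytic
integrals for one fixed potential leave only finitely many resonances, at all
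orders of perturbation theory. The second shows that, for $d=2$, the Hessian
of a series with finitely many resonances sums to a rational function of the
momenta. Its denominator is the angular derivative of a polynomial integral.

Several ideas are borrowed. Lemma~\ref{cont} is a version for natural systems
of the dichotomy for periodic tori in analytic families due to Arnaud,
Massetti and Sorrentino \cite{AMS}. Lemma~\ref{series} uses Poincar\'e's
argument on the destruction of resonant tori. The counting of geodesics in
Section~\ref{geod} goes back to Kozlov \cite{Kozlov}. Lemma~\ref{lines}
adapts the maximum principle for complex Riemann invariants of Bialy and
Mironov \cite{BM} to energies below $\max V$.

The kinetic energy is flat throughout. We prove nothing about natural systems
with curved kinetic energy, or about integrals that are merely smooth.

\section{Proof of the Proposition}

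\subsection{Reduction to two degrees of freedom}

Let $\Pi$ be the plane spanned by two non-parallel wave vectors of $V$, and
put $V^\Pi=\sum_{\gamma\in\Pi}V_\gamma e^{i\gamma\cdot x}$. This is a
real-analytic function on a flat two-torus. We claim that it has finitely
many resonances.

Choose $k''\perp\Pi$ with $\gamma\cdot k''\ne0$ for all
$\gamma\in\Gamma^*\setminus\Pi$. Put $k=k'+sk''$ with $k'\in\Pi$, and expand
$S_l$ in decreasing powers of $s$. For $n_j\notin\Pi$, the leading
coefficient of $n_j\cdot k$ in $s$ is a nonzero constant. So every
coefficient of the expansion is a polynomial in $k'$ with analytic
coefficients, divided by a power of $\prod_{n_j\in\Pi}n_j\cdot k'$. By
(\ref{rec}), the $\gamma$-th Fourier coefficient of $S_l$ is that of $R_l$
times $i/(\gamma\cdot k)$. By induction on $l$, no positive powers of $s$
occur, and the coefficient of $s^0$ has all its wave vectors in $\Pi$ and
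solves (\ref{rec}) for $V^\Pi$. This proves the claim.

It is therefore enough to treat $d=2$ and nonconstant $V$, which we do for
the rest of this section. The point $x$ is always real, but $p$ may be
complex. The products $a\cdot b$ and $a\wedge b=a_1b_2-a_2b_1$ are complex
bilinear. Put
\[
 P=p_1-ip_2,\qquad Q=p_1+ip_2 .
\]
Then $p\cdot p=PQ$ and $p\cdot\nabla=Q\partial+P\bar\partial$, where
$\partial,\bar\partial$ refer to $x_1+ix_2$. The $j$-th wall is a line
$P=t_jQ$ with $|t_j|=1$. We give $p$ and $k$ weight $1$, and $\eps$
weight~$2$. ``Generic $x$'' means $x$ outside a proper analytic subset of
$T^2$.

Solve (\ref{tori}) formally for $k=k(x,p)=p+O(\eps)$, and define the
symmetric matrix
\[
 U(x,p)=(\nabla^2S)\bigl(x,k(x,p)\bigr)=\sum_{l\ge1}\eps^lU_l(x,p).
\]
It has weight $1$, and each $U_l$ is a polynomial in $p$ divided by a power
of $\Delta(p)$. The formal tori are the solutions of $dp=U\,dx$. Let
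$X=p\cdot\nabla-\eps\nabla V\cdot\partial_p$ be the Hamiltonian vector field.
Differentiating the Hamilton--Jacobi equation once and twice gives
\begin{equation}\label{ric}
 Up=-\eps\nabla V,\qquad XU+U^2+\eps\nabla^2V=0 .
\end{equation}

\subsection{Simple poles}

The matrices $U_l$ may have poles of high order on a wall. We show that all
of them come from expanding one displaced simple pole.

\begin{Lemma}\label{simple}
For each $j$ there is a formal series
$P_j=t_jQ+\sum_{l\ge1}\eps^lb_{jl}(x)Q^{1-2l}$, with analytic $b_{jl}$, such
that no coefficient of the series $(P-P_j)U$ has a pole on the $j$-th wall.
\end{Lemma}

\begin{proof}
Put $y=P-t_jQ$. Let $\mathcal B$ be the ring of formal power series in $y$
whose coefficients are Laurent polynomials in $Q$ with analytic coefficients
on $T^2$. Let $e$ be a unit vector along the wall. It is parallel to a vector
of $\Gamma$, so we can average over the closed curves $x+\R e$. We have
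\[
 p\cdot\nabla=Q(\partial+t_j\bar\partial)+y\,\bar\partial ,
\]
and $\partial+t_j\bar\partial$ is a nonzero multiple of $e\cdot\nabla$. Hence
$p\cdot\nabla$ is invertible on the elements of $\mathcal B$ with zero
average.

This is all that the usual normal form algorithm needs. At its $l$-th step,
the part of the coefficient of $\eps^l$ with zero average is removed by the
time-$\eps^l$ map of a Hamiltonian from $\mathcal B$. We get a formal
canonical transformation $\mathrm{id}+O(\eps)$ after which $H_\eps$ is
invariant under translations along $e$. Pulling back $e\cdot p$ gives a
series of weight $1$,
\[
 J=e\cdot p+O(\eps)\in\mathcal B[[\eps]],\qquad XJ=0 .
\]

Expand the rational functions $S_l$ at the wall and consider
$\varphi=J(x,k+\nabla S)$ as an element of $\mathcal B[y^{-1}][[\eps]]$, with
$k$ in place of $p$. It satisfies $(k+\nabla S)\cdot\nabla\varphi=0$. If some
coefficient of $\varphi$ in $\eps$ depended on $x$, the first such
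coefficient would be annihilated by $k\cdot\nabla$. This is impossible, as
$k\cdot\nabla$ multiplies the $\gamma$-th Fourier coefficient by
$i\gamma\cdot k$. So $\varphi$ does not depend on $x$, that is,
$U\partial_pJ=-\nabla J$.

Together with $Up=-\eps\nabla V$ and Cramer's rule, this gives
$WU\in\mathcal B[[\eps]]$ for $W=p\wedge\partial_pJ$. Modulo $\eps$, the
series $W$ is a nonzero constant multiple of $y$. Hence it has a unique
formal root $y=\eta(x,Q,\eps)=O(\eps)$, and $W$ equals $y-\eta$ times a unit
of $\mathcal B[[\eps]]$. Put $P_j=t_jQ+\eta$. This series has weight $1$, so
it has the stated form.
\end{proof}

\subsection{Rational}

Below, a subscript on $G$ or $N$ is the degree of a homogeneous component
in~$p$.

\begin{Lemma}\label{rational}
There are a polynomial $G=G_m+G_{m-2}+\dots$ and a symmetric matrix
polynomial $N=N_{m-1}+N_{m-3}+\dots$ in $p$, with real-valued analytic
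coefficients on $T^2$, such that:
\begin{enumerate}
\item $G_m$ is a product of $m\ge1$ distinct forms $n_j\cdot p$;
\item $U$ is the Taylor series in $\eps$ of
\begin{equation}\label{frac}
 \frac{\eps N_{m-1}+\eps^2N_{m-3}+\dots}{G_m+\eps G_{m-2}+\dots}\,;
\end{equation}
\item for generic $x$, the polynomials $G(x,\cdot)$ and $\tr N(x,\cdot)$ have
no common factor.
\end{enumerate}
\end{Lemma}

\begin{proof}
By Lemma~\ref{simple}, each coefficient of $U\prod_{j=1}^M(P-P_j)$ is a
rational function of $P$ without finite poles. Since $U_l=O(1/P)$, it is a
polynomial in $P$ of degree less than $M$. The differences $P_i-P_j$ are
invertible series, so partial fractions give
\[
 U=\sum_j\frac{\rho_j}{P-P_j},
\]
where the symmetric matrices $\rho_j(x,Q,\eps)$ are formal series in $\eps$.
Discard the indices with $\rho_j\equiv0$ and number the others $1,\dots,m$.
As $V$ is not constant, $m\ge1$. By (\ref{ric}), $\rho_jp=0$ at $P=P_j$.
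Since $p\cdot p=P_jQ\neq0$ there, $\tau_j=\tr\rho_j$ is not identically zero.
Put
\[
 \widehat G=\prod_{j=1}^m(P-P_j),\qquad \widehat N=\widehat G\,U .
\]
These series have weights $m$ and $m+1$. We must show that they contain no
negative powers of $Q$. The argument is that of Fatou's lemma on rational
power series.

Fix a generic $x$, so that all $\tau_j$ are nonzero elements of the field
$\mathbb K=\C(Q)((\eps))$. Let $A=\C[Q,\eps]\subset\mathbb K$. The expansion
of $U_l$ at $P=\infty$ contains only the monomials $Q^sP^{1-2l-s}$, $s\ge0$.
Hence the expansion of $U$ in powers of $1/P$ has coefficients in $A$. In
particular,
\[
 s_r:=\sum_{j=1}^m\tau_jP_j^{\,r}\in A\qquad\text{for all }r\ge0 .
\]
Inverting a Vandermonde matrix, we write $P_j^{\,r}$ as a linear combination
of $s_r,\dots,s_{r+m-1}$ with coefficients in $\mathbb K$ independent of $r$.
So all powers of $P_j$ lie in one finitely generated $A$-module. As $A$ is
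Noetherian, $P_j$ is integral over $A$, and so are the coefficients of
$\widehat G=P^m+\sum_{i<m} g_iP^i$. These coefficients solve the linear
system
\[
 \sum_{i<m}s_{r+i}\,g_i=-s_{r+m},\qquad 0\le r<m,
\]
whose determinant is $\prod_j\tau_j\prod_{i<j}(P_i-P_j)^2\ne0$. So they lie
in the field of fractions of $A$. Since $A$ is integrally closed,
$\widehat G\in A[P]$. The matrix $\widehat N$ is polynomial in $P$, and its
expansion at $P=\infty$ has coefficients in $A$. So its entries also lie in
$A[P]$.

By continuity, negative powers of $Q$ are absent for all $x$. Having fixed
weights, $\widehat G$ and $\widehat N$ are therefore polynomials in
$(p,\eps)$. Multiply both by a constant so that statement 1 holds, and put
$\eps=1$. This defines $G$ and $N$, and statement 2 follows.

For generic $x$ we have $\tr\widehat N\ne0$ at every $P=P_j$. So the
resultant of $\widehat G$ and $\tr\widehat N$ with respect to $P$ is a
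nonzero weighted homogeneous polynomial in $(Q,\eps)$. It stays nonzero at
$\eps=1$. Since the leading coefficient of $G$ in $P$ is constant, this gives
statement 3. Thus $G$ is the reduced denominator of a real rational function,
and its leading part is real. So $G$ is real, and then so is $N$.
\end{proof}

Unless $\eps$ is shown, we now put $\eps=1$ and $U=N/G$. The identities
(\ref{ric}) hold for this rational function, since they hold for the Taylor
series of (\ref{frac}). In particular,
\begin{equation}\label{Np}
 Np=-G\,\nabla V .
\end{equation}

\subsection{A polynomial integral}

Consider the one-form
\[
 \sigma=\frac{p\wedge(G\,dp-N\,dx)}{p\cdot p}.
\]
By (\ref{Np}), it vanishes on $X$.

\begin{Lemma}\label{poly}
There is a real polynomial $F$ in $p$, even or odd, with analytic
coefficients on $T^2$, such that $dF=\sigma$ on every level of $H$. This
holds for all complex $p$ with $p\cdot p\ne0$.
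\end{Lemma}

\begin{proof}
First we show that
\begin{equation}\label{mult}
 XG=\tr N .
\end{equation}
Fix a generic $x$. Multiplying the second equation (\ref{ric}) by $G^2$, we
see that $N^2=(XG)N$ on the curve $G=0$. On this curve $Np=0$, so $\det N=0$
and $N^2=(\tr N)N$. Also $N\ne0$ at all but finitely many of its points.
Hence $XG-\tr N$ vanishes on the curve. The polynomial $G$ has no multiple
factors, because $G_m$ has none, so $G$ divides $XG-\tr N$. But $G_m$ does
not depend on $x$, so $XG-\tr N$ has degree less than $m$. This proves
(\ref{mult}).

Next we show that the formal tori converge. Let $p$ be near a real vector off
the walls. There (\ref{frac}) is analytic in $\eps$ near $0$ and vanishes at
$\eps=0$. The system $dp=U\,dx$ has a formal solution (\ref{tori}) through
every initial point, so it satisfies the Frobenius conditions. Its true
solutions over a bounded domain of $x\in\R^2$ are analytic in $\eps$, and
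their Taylor series are these formal solutions. Hence they are
$\Gamma$-periodic. We obtain a family of invariant Lagrangian graphs,
parametrised by $k$, on which $H_\eps=\frac12|k|^2+O(\eps)$. For small
$\eps>0$ the frequency map is a local diffeomorphism, so nonresonant tori are
dense. After rescaling $p$ we get, for $\eps=1$, an open set fibred by
invariant graphs, in which every continuous integral is a function of~$k$.

Shrinking this set, choose a component $f$ of $k$ with $df\wedge dH\ne0$. As
$f$ is constant on the graphs, $\nabla f=-U\partial_pf$. Differentiating
$Xf=0$ in $p$ gives $X\partial_pf=U\partial_pf$, and we also have $Xp=Up$. So
the nonvanishing function $G_f=p\wedge\partial_pf$ satisfies
$XG_f=(\tr U)G_f$. By (\ref{mult}), $G/G_f$ is an integral, and hence locally
a function of $H$ and $f$. On a level of $H$ the vector $dp-U\,dx$ is
orthogonal to $p$, so
\[
 df=\partial_pf\cdot(dp-U\,dx)=G_f\,\frac{p\wedge(dp-U\,dx)}{p\cdot p}.
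\]
Thus $\sigma=(G/G_f)\,df$ is closed on the levels of $H$ in our open set. By
analyticity, it is closed on every real level $H=h>\max V$.

It remains to integrate $\sigma$. Its period over the circle of momenta at
$x$ is $2\pi$ times the mean of $G$ over that circle. This mean is a
polynomial in $p\cdot p=2(h-V(x))$. As $\sigma$ is closed, it is a polynomial
$b(h)$ independent of $x$. Now $b(V(x))=G(x,0)$, and (\ref{Np}) gives
$G(x,0)\nabla V=0$. Since $V$ is analytic and nonconstant, $b=0$.

Hence there is a polynomial $\widetilde F$ with zero means over the circles
and with $p\wedge\partial_p\widetilde F=G$. On the level $h$, the closed form
$\sigma-d\widetilde F$ vanishes on the circles, so it is the pull-back of a
closed form $\eta_h$ on $T^2$. This form is the mean of
$-(p\wedge N\,dx)/(p\cdot p)$ over the circles. It is polynomial in $h$,
because the mean of the numerator is a polynomial in $p\cdot p$ without
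constant term.

For $h$ in some interval the level contains one of our graphs, on which
$\sigma=0$. So $\eta_h$ is exact for these $h$, and hence for all $h$. Write
$\eta_h=d_xF_0(x,h)$ with $F_0$ polynomial in $h$, and put
$F=\widetilde F+F_0(x,H)$. If $m$ is even, $F$ is even. If $m$ is odd, then
$\eta_h=0$; we take $F_0=0$, and $F$ is odd. The identity
$(dF-\sigma)\wedge dH=0$ is rational in $p$, so it extends to complex~$p$.
\end{proof}

\subsection{The poles do not move}

\begin{Lemma}\label{lines}
$G=G_m$.
\end{Lemma}

\begin{proof}
For real $h$ put $\Lambda=2(h-V)$; this function may change sign. Let
\[
 Y=\{(x,P)\in T^2\times\C:\ |P|^2>|\Lambda(x)|\}.
\]
Setting $Q=\Lambda/P$, we identify $Y$ with the part of the complex level
$H=h$ where $|Q|<|P|$. Then $G$ and $F$ are analytic on $Y$ and holomorphic
in $P$. The function $P^mG$ is a polynomial of degree $2m$ in $P$ with
constant leading coefficient, so the zero set $Z$ of $G$ in $Y$ is bounded.
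The discriminant $\delta(x,h)$ of this polynomial is a polynomial in $h$. It
is nonzero for large $h$, because the factors of $G_m$ are distinct.

Near a simple zero, $Z$ is a graph over $T^2$, and $F|_Z$ is a complex
function $u(x)$. By Lemma~\ref{poly}, $du=-(p\wedge N\,dx)/(p\cdot p)$ where
$\Lambda\ne0$. Since $Np=0$ on $Z$, we get
$Q\,\partial u+P\,\bar\partial u=0$. By continuity this also holds where
$\Lambda=0$. So the Jacobian of $u$ is
\begin{equation}\label{jac}
 |\partial u|^2-|\bar\partial u|^2=|\partial u|^2\bigl(1-|Q/P|^2\bigr)\ge0 .
\end{equation}
It is positive at the points where $\Lambda\ne0$ and $N\ne0$.

Suppose that $G\ne G_m$. We first find a real $h$ for which such a point
exists. For generic $x$, the curve $G(x,\cdot)=0$ has an irreducible
component that is not a line through the origin. On the normalisation of its
projective closure, $Q/P$ is a nonconstant meromorphic function, so it has a
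zero. At infinity $|Q/P|=1$. Hence the zero lies over a finite point, at
which $PQ=0$. The function $PQ=2(H-V(x))$ is not constant on the component.
So near this zero there are infinitely many points with $|Q|<|P|$ and with
distinct real values of $H$. For all but finitely many of them, $N\ne0$,
$H\ne V(x)$ and $\delta(x,H)\ne0$. Fix one such point, and let $h$ be its
energy.

For this $h$, the image $F^2(Z)$ contains an open subset of $\C$. The
multiple zeros form an analytic set with finite fibres over
$\{\delta(\cdot,h)=0\}\ne T^2$. This set has dimension at most one, so its
image under $F^2$ has measure zero. By Sard's theorem we can choose a
non-real $w\in F^2(Z)$ that is attained only at simple zeros and is a regular
value there. Consider the map
\[
 \Psi_w=(G,\,F^2-w):Y\to\C^2 .
\]
It has a zero. At every zero its Jacobian is $4|u|^2|\partial G/\partial P|^2$
times (\ref{jac}), and is therefore positive.

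If points of $Z$ approach the boundary of $Y$, then in the limit $|P|=|Q|$
and $PQ$ is real. So the limit $p$ is real or purely imaginary. As $F$ is
real and even or odd, $F^2$ is real there. Hence the zeros of $\Psi_w$ stay
in a compact subset of $Y$ when $w$ moves vertically away from the real axis.
So the Brouwer degree of $\Psi_w$ at $0$ is defined and does not change under
this motion. It is positive at the start. It is zero for large $|w|$, since
$F$ is bounded on $Z$. This is a contradiction.
\end{proof}

\subsection{Separable}

Equation (\ref{rec}) with $l=1$ shows that every wave vector of $V$ is
parallel to some $n_j$. So $V=\sum_jV_j(n_j\cdot x)$, and
\[
 U_1=-\sum_j\frac{V_j'}{n_j\cdot p}\;n_j\otimes n_j .
\]
The coefficient of $\eps^2$ in the second equation (\ref{ric}) is
\[
 p\cdot\nabla U_2-\nabla V\cdot\partial_pU_1+U_1^2=0 .
\]
By Lemma~\ref{lines} and (\ref{frac}), $U_2$ has only simple poles. So the
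double poles of the other two terms cancel on each wall:
\[
 0=V_j'\,(n_j\cdot\nabla V-V_j')=V_j'\sum_{i\ne j}(n_i\cdot n_j)\,V_i' .
\]
If $V_j$ is not constant, the sum vanishes identically by analyticity. Its
terms have disjoint Fourier supports. Hence $n_i\cdot n_j=0$ whenever
$i\ne j$ and both $V_i$ and $V_j$ are nonconstant. The Proposition is proved.

\section{Proof of the Theorem}

We return to arbitrary $d$. Statement 1 is proved here, and statement 2 in
Section~\ref{geod}.

\subsection{Periodic graphs}

For $h>\max V$, the trajectories of energy $h$ are the geodesics of the
Jacobi metric
\[
 g_h=2(h-V)\,|dx|^2 .
\]
Let $\ell_h(x,y)$ be its distance function on $\R^d$, and let $v\in\Gamma$ be
primitive. A \emph{periodic graph of type $(v,h)$} is an analytic Lagrangian
graph $p=p(x)$ in the level $H=h$, all of whose trajectories are closed and
have homotopy class $v$. The closed form $p\cdot dx$ has $g_h$-norm one and
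calibrates these trajectories. So their lifts minimise length between any two
of their points, and
\begin{equation}\label{line}
 \ell_h(x,x+rv)=rL\qquad\text{for all }x\in\R^d,\ r\in\mathbb N,
\end{equation}
where $L$ is the period of $p\cdot dx$ over $v$. We call $v$ \emph{good} if a
periodic graph of type $(v,h)$ exists for every $h>\max V$.

\begin{Lemma}\label{cont}
Let $E$ be the set of $h$ for which a periodic graph of type $(v,h)$ exists.
If $E$ has an accumulation point in $(\max V,\infty)$, then $v$ is good. The
graphs $p=p_v(x,h)$ are unique and are analytic in $(x,h)$.
\end{Lemma}

\begin{proof}
Let $h_0>\max V$ be an accumulation point. By continuity, (\ref{line}) holds
for $h_0$. So a shortest segment from $x$ to $x+v$, followed by its
translate, is still minimising. Hence $x+v$ is not in the cut locus of $x$:
the segment is unique and its ends are not conjugate. By the implicit
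function theorem, $\ell_h(x,y)$ is analytic in $(x,y,h)$ near the set
$y=x+v$, $h=h_0$. Put
\begin{equation}\label{pv}
 p_v(x,h)=-\partial_x\ell_h(x,y)\big|_{y=x+v}.
\end{equation}
This is the initial momentum of the segment. For $h\in E$ close to $h_0$ it
is the given graph. So, for these $h$, the function $\ell_h(x,x+v)$ does not
depend on $x$, and the form $p_v\cdot dx$ is closed.

Both properties are analytic identities, so they hold for all $h$ near $h_0$.
The first says that the initial and final momenta of each segment agree. The
second says that the graph is Lagrangian, and hence invariant. So $E$
contains a neighbourhood of $h_0$. The set of accumulation points is
therefore open and closed in $(\max V,\infty)$.
\end{proof}

\subsection{Finitely many walls}

We need the following property of $V$:

\begin{quote}
$(*)$ There are finitely many lines through the origin such that, for every
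nonzero $\gamma\in\Gamma^*$ outside them, the hyperplane $\gamma^\perp$
contains a nonempty relatively open cone in which all primitive vectors of
$\Gamma$ are good.
\end{quote}

\begin{Lemma}\label{walls}
Under the hypothesis of statement 1, property $(*)$ holds.
\end{Lemma}

\begin{proof}
We may assume $h_1>\max V$. Put $\Phi=(F_1,\dots,F_d)$ and
$D=\det\partial_p\Phi$. A \emph{regular graph} is a connected component of a
level of $\Phi$ that is a graph over $T^d$ and on which $D\ne0$.

\smallskip\noindent\emph{Step 1: every open cone contains the frequency
vector of a regular graph.}
At high energy our system is a rescaling of $H_\eps$ with small $\eps$. By
the KAM theorem \cite{Poschel}, a set of positive measure in $\{H>h_1\}$ is
filled by invariant Lagrangian graphs with quasi-periodic motion, whose
frequency vectors are nonresonant and lie in the given cone. On each of them
$\Phi$ is constant, so $\{F_i,F_j\}=0$ there. By analyticity the $F_i$
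commute everywhere. The set where $d\Phi$ has rank less than $d$ is closed,
invariant and of measure zero. So one of these graphs has a point outside it,
and therefore avoids it altogether. This graph is regular.

\smallskip\noindent\emph{Step 2: if the frequency vector of a regular graph
is a positive multiple of a primitive $v\in\Gamma$, then $v$ is good.}
The neighbouring levels of $\Phi$ form a family of regular Lagrangian graphs.
We write them as $p=k+\nabla S(x,k)$, where $k$ is the vector of actions and
$S$ is now an analytic function, periodic in $x$. Let $H=\alpha(k)$ on them.
The frequency vector is $\omega=\alpha'(k)$. Differentiating
$\frac12|p|^2+V=\alpha(k)$ twice in a direction $\xi\neq0$ gives
\[
 p\cdot\nabla S_{\xi\xi}+|p_\xi|^2=\alpha_{\xi\xi}.
\]
The first term has time average zero, and $p_\xi$ vanishes nowhere. So
$\alpha''$ is positive definite, and $\omega$ is a local diffeomorphism.
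Along the curve $\omega=sv$ we have
$d\alpha/ds=s\,v\cdot(\alpha'')^{-1}v>0$. Thus there are regular periodic
graphs of type $(v,h)$ for all $h$ in an interval $I$, and Lemma~\ref{cont}
applies.

\smallskip\noindent\emph{Step 3: for such $v$, the graph $p_v(\cdot,h)$ is
regular for all $h>h_1$ outside a discrete set.}
The map $\Phi$ is constant on the graph for $h\in I$, and so, by analyticity,
for all $h>h_1$. Let $T$ be the period of the trajectory through
$(x,p_v(x,h))$. Let $\mu(x,h)$ be the determinant of the block
$\partial x(T)/\partial p(0)$ of the linearised flow at this point. It is
analytic. It does not vanish, because trajectories on an invariant Lagrangian
graph minimise the action and have no conjugate points.

For $h\in I$ we compute with the action-angle variables $k$ and
$x+\partial_kS$. If $B=\partial p/\partial k$, the block equals
$T(B^{-1})^{\top}\alpha''B^{-1}$. Hence
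\[
 \mu=\frac{\det(T\alpha'')}{(\det B)^2},\qquad
 D=\frac{\det\partial_k\Phi}{\det B}.
\]
So $D^2/\mu$ is independent of $x$ for $h\in I$, and therefore for all
$h>h_1$. It is a nonzero analytic function of $h$, and outside its zeros the
graph is regular.

\smallskip\noindent\emph{Step 4: counting.}
Fix $x_0\in T^d$. Let $\mathcal O$ be the open set of all $p$ such that
$(x_0,p)$ lies on a regular graph with $h_1+1<H<h_1+2$. The restriction of
$\Phi$ to the compact set $\{h_1+1\le H\le h_1+2\}$ is definable in the
o-minimal structure $\R_{\rm an}$. In such a structure, the connected
components of the fibres of a definable map form a definable family, and a
definable set has finitely many components \cite{vdD}. So $\mathcal O$ is
definable and has finitely many components. Their images under the frequency
map are connected open sets $\Omega_1,\dots,\Omega_q\subset\R^d$. By Steps
1--3, every nonempty open cone meets one of them.

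Suppose that $s$ distinct hyperplanes through the origin are disjoint from
all the $\Omega_i$. They divide $\R^d$ into more than $s$ open cones. Each
cone meets some $\Omega_i$, and then contains it. Hence $s<q$. So, apart from
finitely many lines of vectors $\gamma$, the hyperplane $\gamma^\perp$ meets
some $\Omega_i$. By Step 2, the cone over this intersection has the property
required in $(*)$.
\end{proof}

\subsection{Finitely many resonances}

\begin{Lemma}\label{series}
If $(*)$ holds, then $V$ has finitely many resonances.
\end{Lemma}

\begin{proof}
Let the $n_j$ be unit vectors along those lines in $(*)$ that meet
$\Gamma^*\setminus\{0\}$. Suppose that $S_1,\dots,S_{l-1}$ have the required
form. Then $R_l=K/\Delta^a$, where $K$ is a homogeneous polynomial in $k$
with analytic coefficients. Denote its Fourier coefficients by $K_\gamma(k)$.

Let $v$ be good, with $\Delta(v)\ne0$, and put $k_0=v/|v|$. For $k$ near
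$k_0$ and small $\eps>0$, the generating function
$k\cdot x+\sum_{i<l}\eps^iS_i(x,k)$ defines canonical coordinates
$(\theta,k)=(x,p)+O(\eps)$. In them
\[
 H_\eps=\alpha(k,\eps)+\eps^lR_l(\theta,k)+O(\eps^{l+1}),
\]
with the same estimate for the derivatives of the remainder.

The level $H_\eps=\frac12$ is a rescaling of the level $H=1/(2\eps)$. So
through every $x$ passes a closed trajectory of class $v$ on this level. It
is minimising, so its period is bounded as $\eps\to0$. Since
$\dot p=O(\eps)$ and $\oint p\,dt=v$, its momentum is $k_0+O(\eps)$ and its
period is $|v|+O(\eps)$. Dividing $\oint\dot k\,dt=0$ by $\eps^l$ and letting
$\eps\to0$, we obtain
\[
 \int_0^{|v|}\nabla R_l(x+tk_0,k_0)\,dt=0\qquad\text{for all }x .
\]
That is, $K_\gamma(v)=0$ for all nonzero $\gamma\perp v$.

If $\gamma$ is not parallel to any $n_j$, then by $(*)$ the directions of
such vectors $v$ are dense in an open cone of $\gamma^\perp$. So $K_\gamma$
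is divisible by $\gamma\cdot k$. Consequently $\Delta K_\gamma$ is divisible
by $\gamma\cdot k$ for every $\gamma\ne0$. On polynomials of a fixed degree,
multiplication by a linear form of norm one is uniformly bounded below. So
the coefficients of the quotients decay exponentially in $|\gamma|$, as those
of $K_\gamma$ do. Hence
\[
 S_l=\frac1{\Delta^{a+1}}\sum_{\gamma\ne0}
 \frac{i\,\Delta K_\gamma}{\gamma\cdot k}\,e^{i\gamma\cdot x}
\]
has the required form and solves (\ref{rec}).
\end{proof}

Lemmas~\ref{walls} and \ref{series}, together with the Proposition, prove
statement 1 of the Theorem.

\section{Geodesic flows with analytic integrals}\label{geod}

Let $d=2$. By Maupertuis's principle, statement 2 concerns the geodesic flows
of the metrics $g_h$. It says that if $V$ is not separable, then at most
countably many of these flows have a nonconstant analytic integral on the
unit tangent bundle.

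We use classical facts of Morse and Hedlund about a Riemannian metric on
$T^2$ and a primitive class $v$; see \cite{Bangert}. The shortest closed
geodesics of class $v$ are simple and pairwise disjoint, and their lifts
minimise length between any two of their points. From every point starts a
geodesic ray that either is one of them or is asymptotic to one of them.

\begin{Lemma}\label{level}
If a level $H=h>\max V$ carries a nonconstant real-analytic integral $f$,
then periodic graphs of type $(v,h)$ exist for all but finitely many
primitive $v$.
\end{Lemma}

\begin{proof}
Being analytic on a compact manifold, $f$ has finitely many critical values.
Suppose that, for infinitely many $v$, all shortest closed geodesics of class
$v$ lie on critical levels of $f$. Then the rays asymptotic to them also lie
on critical levels. Different classes give different rays. So, over every
point of $T^2$, the function $f$ takes critical values at infinitely many
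momenta. By analyticity it is constant on every circle of momenta, with a
value from a finite set. Then $f$ is constant, which is excluded.

Hence, for all but finitely many $v$, a shortest closed geodesic of class $v$
lies on a component $\mathcal T$ of a regular level of $f$. This is a
Lagrangian torus, on which the flow has no fixed points and preserves an area
form. As one trajectory on it is closed, all are closed and homotopic. They
have the same length $\oint p\cdot dx$, so they are all shortest.
Consequently the projection $\mathcal T\to T^2$ is injective, and by
invariance of domain it is bijective. Thus (\ref{line}) holds. As in the
proof of Lemma~\ref{cont}, $\mathcal T$ is the analytic graph (\ref{pv}).
\end{proof}

By Lemma~\ref{cont}, a vector $v$ that is not good has periodic graphs for at
most countably many $h$. Under the hypothesis of statement 2, we can choose a
level with an analytic integral outside all these countable sets.
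Lemma~\ref{level} then shows that only finitely many primitive $v$ are not
good. This is property $(*)$. By Lemma~\ref{series} and the Proposition, $V$
is separable. The proof of the Theorem is complete.

\section{What to do next}

The following questions are not answered here:

\begin{enumerate}
\item Does the Theorem hold for a nonconstant potential and an arbitrary
analytic metric on $T^2$, with Liouville separation as the conclusion? We
used flatness to make the system a perturbation of free motion at high
energy.

\item Does every analytic potential on a flat torus that is not separable
have positive topological entropy on some energy level?

\item For $d\ge3$, is it enough to have the integrals on one bounded band of
energies?

\item Is there an analogous theorem for potentials on the round sphere? The
kinetic energy of the system in \cite{DM} does not have constant curvature.
\end{enumerate}

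\begin{thebibliography}{99}

\bibitem{AA} S.~V.~Agapov, D.~N.~Aleksandrov, Fourth-degree polynomial
integrals of a natural mechanical system on a two-dimensional torus,
Math. Notes 93 (2013), 780--783.

\bibitem{AMS} M.-C.~Arnaud, J.~E.~Massetti, A.~Sorrentino, On the fragility
of periodic tori for families of symplectic twist maps, Adv. Math. 429
(2023), 109175.

\bibitem{Bangert} V.~Bangert, Mather sets for twist maps and geodesics on
tori, Dynamics Reported 1 (1988), 1--56.

\bibitem{Bialy} M.~Bialy, First integrals that are polynomial in the momenta
for a mechanical system on the two-dimensional torus, Funct. Anal. Appl. 21
(1987), 310--312.

\bibitem{BM} M.~Bialy, A.~E.~Mironov, Cubic and quartic integrals for
geodesic flow on 2-torus via system of hydrodynamic type, Nonlinearity 24
(2011), 3541--3554; arXiv:1101.3449.

\bibitem{BMMT} A.~Bolsinov, V.~S.~Matveev, E.~Miranda, S.~Tabachnikov, Open
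problems, questions and challenges in finite-dimensional integrable systems,
Philos. Trans. Roy. Soc. A 376 (2018), 20170430; arXiv:1804.03737.

\bibitem{Combot} T.~Combot, Rational integrability of trigonometric
polynomial potentials on the flat torus, arXiv:1702.01432.

\bibitem{DK} N.~V.~Denisova, V.~V.~Kozlov, Polynomial integrals of reversible
mechanical systems with a two-dimensional torus as the configuration space,
Sb. Math. 191 (2000), 189--208.

\bibitem{DKT} N.~V.~Denisova, V.~V.~Kozlov, D.~V.~Treshchev, Remarks on
polynomial integrals of higher degrees for reversible systems with toral
configuration space, Izv. Math. 76 (2012), 907--921.

\bibitem{vdD} L.~van den Dries, C.~Miller, Geometric categories and o-minimal
structures, Duke Math. J. 84 (1996), 497--540.

\bibitem{DM} H.~R.~Dullin, V.~S.~Matveev, A new integrable system on the
sphere, Math. Res. Lett. 11 (2004), 715--722; arXiv:math/0406209.

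\bibitem{Henheik} J.~Henheik, Deformational rigidity of integrable metrics on
the torus, arXiv:2210.02961.

\bibitem{Kozlov} V.~V.~Kozlov, Topological obstructions to the integrability
of natural mechanical systems, Soviet Math. Dokl. 20 (1979), 1413--1415.

\bibitem{KT} V.~V.~Kozlov, D.~V.~Treshchev, On the integrability of
Hamiltonian systems with toral position space, Math. USSR-Sb. 63 (1989),
121--139.

\bibitem{Mironov} A.~E.~Mironov, On polynomial integrals of a mechanical
system on a two-dimensional torus, Izv. Math. 74 (2010), 805--817.

\bibitem{Poincare} H.~Poincar\'e, Les m\'ethodes nouvelles de la m\'ecanique
c\'eleste, vol.~1, Gauthier-Villars, Paris, 1892.

\bibitem{Poschel} J.~P\"oschel, Integrability of Hamiltonian systems on
Cantor sets, Comm. Pure Appl. Math. 35 (1982), 653--696.

\end{thebibliography}

\end{document}
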